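\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem*{thm-Main}{Theorem~\ref{thm:Main}}
\newtheorem*{thm-Gauss}{Theorem~\ref{thm:Gauss}}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Sys}{\operatorname{\mathsf{Sys}}}
\newcommand{\Systor}{\operatorname{\mathsf{Sys}_{tor}}}
\newcommand{\Vol}{\operatorname{\mathsf{Vol}}}
\newcommand{\FillRad}{\operatorname{\mathsf{FillRad}}}
\newcommand{\Scal}{\operatorname{\mathsf{Scal}}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\RP}{\mathbb{R}P}
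\newcommand{\tM}{\tilde M}

\begin{document}

\title[A Macroscopic Geroch Inequality]{On Systoles and a Sharp Macroscopic Geroch Inequality for Aspherical Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,g)$ be a closed essential $n$-manifold. Suppose that its universal cover carries a Markov kernel whose Fisher metric is at most $g$ and whose conditional entropy power $N$ is smaller than the euclidean value $1$. We show that some non-trivial torsion element of $\pi_1(M)$ is represented by a short loop, so that
\[
\Sys(M,g)^2 \leq \frac{16\,n\,N}{1-N}.
\]
The threshold $N=1$ is optimal. For every closed aspherical manifold, and at every scale, we deduce that the gaussian-weighted volumes of the universal cover cannot all be both smaller and no faster growing than those of $\R^n$. This is a differential form of the Generalized Geroch Conjecture, with the exact constant. As the scale tends to zero, it becomes the non-existence of positive scalar curvature on aspherical manifolds. The proof is by Morse theory on a space of probability measures.
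\end{abstract}

\maketitle

\section{Introduction}

The \emph{systole} $\Sys(M,g)$ of a closed riemannian $n$-manifold is the least length of a non-contractible loop. We call $M$ \emph{essential} if its fundamental class survives in the homology of $\pi_1(M)$; aspherical manifolds and $\RP^n$ are examples. An essential manifold with large systole cannot be much smaller than euclidean space. This article concerns the exact threshold: can it be smaller at all?

\subsection{Volume of Balls}

Gromov \cite{Gromov:Filling} bounded the systole of an essential manifold in terms of its volume. For manifolds of maximal mod $2$ cup-length, Guth \cite{Guth:Hyp} and Nakamura \cite{Nakamura} obtained much better constants from nearly minimal hypersurfaces; Nakamura's inequality is $\Sys^n\le n!\Vol$. A constant of the same order is now known in general \cite{Nabutovsky}.

\begin{thmalpha}[Gromov, Nabutovsky] \label{thm:Nab}
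Every closed essential riemannian $n$-manifold satisfies $\Sys(M,g)\le n\Vol(M,g)^{1/n}$.
\end{thmalpha}

For aspherical manifolds there is a statement at every scale \cite{Guth:Balls}.

\begin{thmalpha}[Guth] \label{thm:Guth}
For every $r>0$, the universal cover of a closed aspherical riemannian $n$-manifold contains a ball of radius $r$ with volume at least $c_nr^n$, where $c_n>0$ depends only on $n$.
\end{thmalpha}

Gromov \cite{Gromov:Large} conjectured that $c_n$ may be taken to be the volume of the euclidean unit ball. For tori this is the \emph{Generalized Geroch Conjecture} \cite{Guth:Metaphors}, which is singled out in \cite[\S4.3]{Nakamura} as a goal for the hypersurface method. Chodosh and Vikman \cite{CV} recently settled dimension $2$ using uniformization. For manifolds with non-negative Ricci curvature, Kong and Zhu \cite{KZ} showed that a uniform deficit in the volume of unit balls lowers the order of volume growth.

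\subsection{Scalar Curvature}

As $r\to0$, the conjecture forbids positive scalar curvature. This limiting statement is due to Schoen and Yau \cite{SY} and Gromov and Lawson \cite{GL} for tori. For aspherical manifolds of arbitrary dimension it was proved only recently \cite{OpenAI}, by graph deformations that reduce the problem to minimal hypersurface theory.

\begin{thmalpha}[OpenAI] \label{thm:PSC}
A closed oriented rationally essential manifold of dimension at least $2$ has no metric of positive scalar curvature. In particular, no closed aspherical manifold has one.
\end{thmalpha}

Theorem~\ref{thm:Guth} holds at all scales but loses a constant, and so it says nothing about scalar curvature. Theorem~\ref{thm:PSC} is exact but infinitesimal. We prove an inequality for all aspherical manifolds that is exact and holds at all scales.

\subsection{Short Kernels}

A \emph{kernel} $K$ on a riemannian $n$-manifold $(X,g)$ assigns to each $x\in X$ a probability measure $K_x$ on a fixed measurable space $Z$. One may think of a noisy observation of $x$. Write $K\varphi(x)=\int\varphi\,dK_x$. We call $K$ \emph{short} if, for every bounded measurable $\varphi$, the function $K\varphi$ is $C^1$ and
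\begin{equation} \label{eqn:Short}
|d(K\varphi)|_g^2(x)\le \Var_{K_x}(\varphi).
\end{equation}
This says that the Fisher information metric of $K$ is at most $g$.

By a \emph{state} we mean a probability measure $\mu$ on $X$ with bounded, compactly supported density. Let $h(\mu)=-\int\mu\log\mu\,d\Vol$ be its entropy, and let $I_K(\mu)$ be the mutual information between a $\mu$-random point and its observation. The difference $h-I_K$ is the entropy that remains after the observation. We set
\[
N(K):=\frac1{2\pi e}\,\sup_\mu\,\exp\Big(\frac2n\big(h(\mu)-I_K(\mu)\big)\Big).
\]
On $\R^n$, the kernel that adds a standard gaussian vector is short and has $N(K)=1$.

Let $\Systor(M,g)\ge\Sys(M,g)$ be the least length of a loop representing a non-trivial element of finite order in $\pi_1(M)$. It is infinite if $\pi_1(M)$ is torsion-free. Our main result is proved in \S\ref{sec:Open}.

\begin{thm-Main}
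Let $(M,g)$ be a closed essential riemannian $n$-manifold, and let $K$ be a short kernel on its universal cover with $N=N(K)<1$. Then
\[
\Systor(M,g)^2\le\frac{16\,n\,N}{1-N}.
\]
In particular, if $\pi_1(M)$ is torsion-free, every short kernel has $N(K)\ge1$.
\end{thm-Main}

Flat tori show that the threshold $1$ is optimal. The round $\RP^n$ shows that $16$ cannot be replaced by a number below $\pi^2(n-1)/n$; see \S\ref{ssec:Scal}.

\subsection{Applications}

For $x$ in the universal cover $\tM$ and $\sigma>0$, consider the \emph{gaussian volume}
\[
V(x,\sigma):=(2\pi\sigma^2)^{-n/2}\int_{\tM}e^{-d(x,z)^2/2\sigma^2}\,d\Vol(z).
\]
It is a weighted average, over all radii, of the ratio between the volume of a ball about $x$ and the volume of the euclidean ball. Let $\gamma_{x,\sigma}$ be the probability measure proportional to the integrand.

\begin{thm-Gauss}
Let $M$ be a closed aspherical manifold, or any closed essential manifold with torsion-free fundamental group. For every metric on $M$ and every $\sigma>0$, there is a point $x\in\tM$ with
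\[
\int\log V(z,\sigma)\,d\gamma_{x,\sigma}(z)+\sigma\,\frac{\partial}{\partial\sigma}\log V(x,\sigma)\ge0.
\]
In particular, at no scale can $V<1$ and $\partial V/\partial\sigma\le0$ both hold on all of $\tM$.
\end{thm-Gauss}

Equality holds for flat metrics. As $\sigma\to0$, the left side is $-\frac12\sigma^2\Scal(x)+o(\sigma^2)$. We thus obtain a new proof of the aspherical case of Theorem~\ref{thm:PSC}, with no minimal hypersurfaces or Dirac operators. At the other extreme, the version of our theorem for closed manifolds can be applied to the kernel that observes nothing. It then replaces the factor $n$ in Theorem~\ref{thm:Nab} by $3\sqrt n$ (Corollary~\ref{coro:Vol}).

We do not prove Gromov's conjecture in its original form. Our inequality uses gaussian weights in place of balls, and it involves the rate of growth as well as the volume.

\subsection{Method}

We replace the points of a manifold by small gaussian measures, and push this family toward larger entropy while controlling the size of its members. The entropy is concave in every direction. The size fails to be convex only by an amount whose trace on $n$-planes is bounded. The two effects balance exactly, so every obstruction has Morse index less than $n$, and an $n$-cycle can be pushed until the entropy runs out. This happens if $N<1$.

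The index argument is modeled on the theory of $p$-convex manifolds of Sha \cite{Sha} and Wu \cite{Wu}. Replacing points by measures goes back to Gromov \cite{Gromov:Filling} and to Besson, Courtois and Gallot \cite{BCG}. The bookkeeping of variance against entropy resembles Eldan's stochastic localization \cite{Eldan}. On $\R^n$, the bound $N(K)\ge1$ is a form of the inequalities of Stam \cite{Stam} and Efroimovich \cite{Efr}, and the link between such inequalities and scalar curvature is familiar from Perelman \cite{Perelman}. The auxiliary parameter manifold in \S\ref{sec:Open} is adapted from \cite{OpenAI}.

\subsection{Conventions}

The manifold $M$ is smooth and connected. Homology has coefficients in $\Z$ if $M$ is orientable and in $\Z/2\Z$ otherwise. We identify a state with its density. A kernel is \emph{finite} if $Z$ is finite, and a finite kernel is \emph{positive} if the probabilities $K_x(\{z\})$ have a positive lower bound. We use the standard facts that mutual information does not increase when the observation is processed, and that it is the supremum of its values over finite partitions of $Z$ \cite{Gray}. We write $d_\mu(x)=\int d(x,y)\,d\mu(y)$ and
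\[
D(\mu):=\int d_\mu\,d\mu
\]
for the mean distance. Note that $d_\mu(y)\le D(\mu)$ for some point $y$.

\section{Closed Manifolds} \label{sec:Closed}

In this section we set up the Morse theory and apply it to kernels on a closed manifold. The lemmas will be used again in \S\ref{sec:Open}, so $X$ denotes any connected riemannian cover of a closed $n$-manifold.

\subsection{Size and Entropy}

Let $K$ be a positive finite kernel on $X$. For a state $\mu$ and a non-constant function $\varphi$ on $Z$, put
\[
a_\varphi(\mu)=\Var_\mu(K\varphi),\qquad b_\varphi(\mu)=\int\Var_{K_x}(\varphi)\,d\mu(x)>0.
\]
We define the \emph{size} and the \emph{remaining entropy} of $\mu$ by
\begin{equation} \label{eqn:Size}
S(\mu):=\max\Big\{\sup_\varphi\frac{a_\varphi(\mu)}{b_\varphi(\mu)},\ \sup_f\Var_\mu(f),\ \frac{D(\mu)^2}{4n}\Big\},\qquad H(\mu):=h(\mu)-I_K(\mu),
\end{equation}
where $f$ ranges over $1$-Lipschitz functions. We may normalize $\varphi$ to be a unit vector with sum zero, and $f$ to vanish at a base point. Then $S=\max_{j\in J}S_j$ for a compact family of functions $S_j$. Both $S$ and $H$ are $L^1$-continuous on states with a common bound and a common compact support. We compare them through the function
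\[
\psi(S):=\frac n2\log\frac{2\pi e\,S}{1+S},\qquad \frac{n}{\psi'(S)}=2S(1+S).
\]

For small $s>0$, take the gaussian measure on $T_xX$ with covariance $s^2\,\mathrm{Id}$, condition it on the ball of radius $\sqrt s$, and let $\nu_x$ be its image under $\exp_x$. For fixed $s$, the density $\nu_x$ is bounded above and below on $B(x,\sqrt s)$ uniformly in $x$, and $x\mapsto\nu_x$ is continuous in $L^1$.

\begin{lem} \label{lem:Gauss}
Let $\eta>0$. If $s$ is small enough, then for every $x\in X$ we have $d_{\nu_x}(x)\le\sqrt n\,s$, and $I_K(\nu_x)\le ns^2$ for every short kernel $K$. Moreover, for every short positive finite kernel,
\[
\psi(S(\nu_x))-\eta/2<\tfrac n2\log(2\pi es^2)<H(\nu_x)+\eta/2.
\]
\end{lem}

\begin{proof}
All errors below are uniform in $x$ as $s\to0$. The bound on $d_{\nu_x}(x)$ and the estimate $h(\nu_x)=\frac n2\log(2\pi es^2)+o(1)$ are immediate in normal coordinates. A gaussian measure conditioned on a convex set satisfies the gaussian Poincar\'e and logarithmic Sobolev inequalities, since it is a $1$-Lipschitz image of the gaussian \cite{Caffarelli}. The map $\exp_x$ is $(1+o(1))$-Lipschitz on our ball. Hence, for Lipschitz functions $u$,
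\[
\Var_{\nu_x}(u)\le(1+o(1))s^2\!\int|du|^2d\nu_x,\qquad \Ent_{\nu_x}(u^2)\le3s^2\!\int|du|^2d\nu_x .
\]
The first inequality and \eqref{eqn:Short} bound the first two terms in \eqref{eqn:Size} by $(1+o(1))s^2$. The third term is at most $s^2$, because $D(\nu_x)\le2d_{\nu_x}(x)$. Thus $S(\nu_x)\le(1+o(1))s^2$.

Let $k_1,\dots,k_r$ be the probabilities of the parts of a finite partition of $Z$, as functions on $X$. Given a tangent vector $v$, apply \eqref{eqn:Short} to the function equal to $dk_i(v)/k_i$ on each part with $k_i>0$. This gives $\sum dk_i(v)^2/k_i\le|v|^2$. So each $\sqrt{k_i}$ is Lipschitz, and $\sum|d\sqrt{k_i}|^2\le n/4$ almost everywhere. The mutual information for this partition is $\sum\Ent_{\nu_x}(k_i)\le ns^2$. The lemma follows.
\end{proof}

\begin{lem} \label{lem:Finite}
Let $K$ be a short kernel, let $X_1\subset X$ be compact, and let $B,\eta>0$. There is a short positive finite kernel $K'$ such that $I_{K'}(\mu)\ge I_K(\mu)-\eta$ for all states $\mu\le B$ supported in $X_1$.
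\end{lem}

\begin{proof}
Let $\mu_0$ be an average of finitely many, say $r$, of the $\nu_x$, chosen so that $\mu_0$ has a positive lower bound on $X_1$. Then $I_K(\mu_0)\le ns^2+\log r<\infty$. There is $t\in(0,1)$ such that, for each $\mu$ in question, $\mu_0=t\mu+(1-t)\mu'$ for some state $\mu'$.

Write $I_{\mathcal P}$ for the mutual information of a finite partition $\mathcal P$ of $Z$. The difference $I_{\mathcal P}(\mu_0)-tI_{\mathcal P}(\mu)-(1-t)I_{\mathcal P}(\mu')$ is the information that the observation carries about the choice between $\mu$ and $\mu'$. It can only increase when $\mathcal P$ is refined. Hence, for any refinement $\mathcal P'$,
\[
t\big(I_{\mathcal P'}(\mu)-I_{\mathcal P}(\mu)\big)\le I_{\mathcal P'}(\mu_0)-I_{\mathcal P}(\mu_0)\le I_K(\mu_0)-I_{\mathcal P}(\mu_0).
\]
Choose $\mathcal P$ so that the right side is less than $t\eta/2$. Finally, with a small probability, replace the observed part by a uniformly random one. This makes the kernel positive and changes its mutual information by a uniformly small amount. Processing the observation preserves \eqref{eqn:Short}, since conditional expectation decreases variance.
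\end{proof}

\subsection{Convexity on $n$-Planes}

Given a positive definite quadratic form $Q$, we call a quadratic form \emph{$n$-positive} if the sum of its values on every $Q$-orthonormal $n$-frame is positive.

Let $P$ be a product of open simplices, with barycentric coordinates $p_l$. Let $\mu_p=\sum_lp_l\lambda_l$ be a family of states, where the $\lambda_l$ are bounded, non-negative and compactly supported. We regard $S_j$, $S$ and $H$ as functions on $P$. The functions $S_j$ and $H$ are smooth. Let
\begin{equation} \label{eqn:Hplus}
H^+(p)=H(\mu_p)+(\text{an affine function of }p)+\varepsilon\sum_l\log p_l,\qquad\varepsilon>0.
\end{equation}
The following computation is the source of the sharp constant.

\begin{lem}[Convexity Lemma] \label{lem:Convex}
The form $Q=-\Hess H^+$ is positive definite. If $S_j=S$ at a point of $P$, then at that point the form
\begin{equation} \label{eqn:Convex}
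\Hess S_j+B\,(dS_j)^2+Q/\psi'(S)
\end{equation}
is $n$-positive for all large $B$.
\end{lem}

\begin{proof}
Let $Y$ be a random point with law $\mu=\mu_p$, and let $\zeta\in Z$ be its observation. A tangent vector $v$ to $P$ changes $\mu$ at the rate $u\mu$, where $u$ is bounded and $\E\,u(Y)=0$. Put $\bar u(z)=\E[u(Y)\mid\zeta=z]$. Since $I_K(\mu)$ is the entropy of $\zeta$ minus a linear function of $\mu$,
\[
-\Hess H(v,v)=\E\,u(Y)^2-\E\,\bar u(\zeta)^2 .
\]
We have $\E\,\bar u^2=a_{\bar u}+b_{\bar u}$ and $a_{\bar u}\le Sb_{\bar u}$, so $a_{\bar u}\le\frac S{1+S}\E\,\bar u^2$. Also
\[
(\E\,\bar u^2)^2=\big(\E[u\cdot K\bar u]\big)^2\le a_{\bar u}\,\E\,u^2.
\]
Therefore $\E\,\bar u^2\le\frac S{1+S}\E\,u^2$, that is, $-\Hess H(v,v)\ge\E\,u^2/(1+S)$. The last term of \eqref{eqn:Hplus} is strictly concave. So $Q$ is positive definite, and there is $\Lambda<1+S$ with $\E\,u^2\le\Lambda\,Q(v,v)$ for all $v$.

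Let $v_1,\dots,v_n$ be $Q$-orthonormal. The Gram matrix of the corresponding functions $u_1,\dots,u_n\in L^2(\mu)$ has operator norm at most $\Lambda$. The form $Q/\psi'(S)$ contributes $2S(1+S)>2S\Lambda$ to the sum over this frame. We examine the three kinds of $S_j$.

For any fixed function $f$, Bessel's inequality gives
\begin{equation} \label{eqn:Bessel}
\sum_i\Hess\big(\Var_\mu f\big)(v_i,v_i)=-2\sum_i\big(\E[fu_i]\big)^2\ge-2\Lambda\Var_\mu f .
\end{equation}
This settles the case $S_j=\Var_\mu f$.

If $S_j=a_\varphi/b_\varphi$, then $b_\varphi$ is affine, so
\[
\Hess S_j=\frac{\Hess a_\varphi}{b_\varphi}-2\,dS_j\,\frac{db_\varphi}{b_\varphi}.
\]
By \eqref{eqn:Bessel} with $f=K\varphi$, the first term contributes at least $-2S\Lambda$. The second term together with $B(dS_j)^2$ is at least $-(db_\varphi/b_\varphi)^2/B$, which is negligible for large $B$.

Finally, let $S_j=D^2/4n$, so that $D=2\sqrt{nS}$. Put $d^\circ(y,y')=d(y,y')-d_\mu(y')$. Each function $d(\cdot,y')$ is $1$-Lipschitz, so $\|d^\circ\|^2\le S$ in $L^2(\mu\otimes\mu)$. Moreover $\|\sum u_i\otimes u_i\|^2\le n\Lambda^2$. Since the $u_i$ have mean zero,
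\[
\sum_i\Hess D(v_i,v_i)=2\Big\langle d^\circ,\sum_iu_i\otimes u_i\Big\rangle\ge-2\Lambda\sqrt{nS}.
\]
As $\Hess S_j\ge\frac D{2n}\Hess D$, the contribution is again at least $-2S\Lambda$.
\end{proof}

\subsection{Morse Index}

We now allow the data to depend continuously on a point $c$ of a closed manifold $C$. In this section $C$ will be a point.

\begin{lem}[Index Lemma] \label{lem:Index}
Let $C$ be a closed $m$-manifold and $J$ a compact metrizable space. Let $H^+$ and $S_j$, $j\in J$, be functions on $C\times P$ that are jointly continuous in $(j,c,p)$ together with their first two derivatives in $p$. Suppose that $S=\max_jS_j$ has a positive lower bound, that $H^+\to-\infty$ uniformly at $\partial P$, and that the conclusion of Lemma~\ref{lem:Convex} holds on every fiber $\{c\}\times P$. For $T\in\R$, put
\[
\Omega=\{\psi(S)<H^+\},\qquad\Omega_T=\Omega\cap\{H^+>T\}.
\]
Then $H_k(\Omega,\Omega_T)=0$ for all $k\ge n+m$.
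\end{lem}

\begin{proof}
Let $(L,L_T)\subset(\Omega,\Omega_T)$ be a compact pair. It suffices to find a pair between these two with no homology in degrees $k\ge n+m$. Choose $\delta>0$ with $\psi(S)-H^+<-5\delta$ on $L$ and $H^+>T+5\delta$ on $L_T$. We work on the compact set $\mathcal K=\{\psi(S)\le H^++1\}$.

We first smooth the data. Here all derivatives are taken along the fibers. By compactness there are $B,\theta>0$ such that, on $\mathcal K$, the sum of \eqref{eqn:Convex} over every orthonormal $n$-frame is at least $\theta$ whenever $S_j\ge S-\theta$. Choose a finite set $J'\subset J$ such that $\max_{J'}S_j$ is very close to $S$ on $\mathcal K$, and put $S'=b^{-1}\log\sum_{J'}e^{bS_j}$. With the weights $w_j=e^{b(S_j-S')}$, whose sum is $1$,
\[
\Hess S'+b\,(dS')^2=\sum_{j\in J'}w_j\big(\Hess S_j+b\,(dS_j)^2\big).
\]
As $b\to\infty$, the function $S'$ tends uniformly to $\max_{J'}S_j$, and the total weight of the indices with $S_j<S-\theta$ tends uniformly to zero. Hence, for suitable $J'$, $b$ and $B'$, the function $\Theta=\psi(S')$ is close to $\psi(S)$, and on $\mathcal K$
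\begin{equation} \label{eqn:Smooth}
Q>0,\qquad\Hess\Theta+B'(d\Theta)^2+Q\ \text{ is $n$-positive.}
\end{equation}
These conditions are open. After mollifying in $p$ and using a fine partition of unity on $C$, we may therefore assume that $\Theta$ and $H^+$ are smooth near $\mathcal K$ and differ by less than $\delta$ from $\psi(S)$ and the original $H^+$.

Let $r\in(-3\delta,-2\delta)$ be a regular value of $\Phi=\Theta-H^+$. Then $\Omega'=\mathcal K\cap\{\Phi\le r\}$ is a compact manifold with boundary, and $L\subset\Omega'\subset\Omega$. Add the same $C^2$-small function to $H^+$ and to $\Theta$, so that $-H^+$ is a Morse function on $\Omega'$ with no critical points on $\partial\Omega'$ and with Morse restriction to $\partial\Omega'$. Choose $T'\in(T+2\delta,T+3\delta)$ regular for $H^+$ and for its restriction, and put $\Omega'_T=\Omega'\cap\{H^+\ge T'\}$. Then $L_T\subset\Omega'_T\subset\Omega_T$.

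By Morse theory for manifolds with boundary \cite{Braess}, $\Omega'$ is obtained from $\Omega'_T$, up to homotopy, by attaching cells. There is one for each interior critical point of $-H^+$, and one for each boundary point where
\[
-dH^++\omega\,d\Phi=0\quad\text{with }\omega>0.
\]
The dimension of the cell is the index of $-H^+$ or of its restriction to the boundary, respectively. At an interior point the index is at most $m$, because $Q>0$.

At a boundary point as above, the Hessian of the restriction is the form $\Hess(-H^++\omega\Phi)$ on $\ker d\Phi$. The vectors of $\ker d\Phi$ that are tangent to the fiber form a subspace of codimension at most $m$. On this subspace $dH^+=0$ and $d\Theta=0$, and the Hessian equals
\[
Q+\omega\,(\Hess\Theta+Q).
\]
By \eqref{eqn:Smooth}, it is not negative definite on any $n$-plane in this subspace. So the index is at most $n-1+m$, and $H_k(\Omega',\Omega'_T)=0$ for $k\ge n+m$.
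\end{proof}

\subsection{Filling Radius}

Embed a closed manifold $M$ in $L^\infty(M)$ by $x\mapsto d(x,\cdot)$. The \emph{filling radius} is the infimum of those $r$ for which the fundamental class vanishes in the $r$-neighborhood of $M$.

\begin{thm} \label{thm:Closed}
If a closed riemannian $n$-manifold $(M,g)$ carries a short kernel $K$ with $N=N(K)<1$, then
\[
\FillRad(M,g)^2\le\frac{4\,n\,N}{1-N}.
\]
\end{thm}

\begin{proof}
Fix $N'\in(N,1)$, and set
\begin{equation} \label{eqn:Constants}
T=\tfrac n2\log(2\pi eN'),\qquad5\eta=\tfrac n2\log(N'/N),\qquad D_0=2\sqrt{nN'/(1-N')}.
\end{equation}
Observe that $\psi(S(\mu))<T$ implies $D(\mu)<D_0$. Choose $s<1$ as in Lemma~\ref{lem:Gauss}, with $4\sqrt n\,s<D_0$. By Lemma~\ref{lem:Finite}, there is a short positive finite kernel for which $H\le T-4\eta$ on all mixtures of the $\nu_x$. We use it to define $S$ and $H$.

Take a fine finite net $\{x_l\}$ in $M$. Let $P$ be the open simplex on this net, and put $\mu_p=\sum p_l\nu_{x_l}$. A partition of unity, perturbed to be positive, gives a continuous map $\iota\colon M\to P$ with $\mu_{\iota(x)}$ as close to $\nu_x$ in $L^1$ as we wish. Put
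\[
H^+(p)=H(\mu_p)+2\eta+\varepsilon\sum\log p_l .
\]
If the approximation is close and $\varepsilon$ is then chosen small, Lemma~\ref{lem:Gauss} gives $\iota(M)\subset\Omega$. We may also assume $d_{\mu_{\iota(x)}}(x)\le2\sqrt n\,s$. The function $S$ has a positive lower bound, since $D$ is positive on the closed simplex. As $H^+<T$ everywhere, $\Omega_T$ is empty, and Lemmas~\ref{lem:Convex} and~\ref{lem:Index} give $H_n(\Omega)=0$.

On $\Omega$ we have $D(\mu_p)<D_0$. Since $\|d_\mu-d(y,\cdot)\|_\infty\le d_\mu(y)$ for all $y$, the map $p\mapsto d_{\mu_p}$ sends $\Omega$ into the $D_0$-neighborhood of $M$. Its composition with $\iota$ is linearly homotopic to the embedding within that neighborhood. Hence $\FillRad(M,g)\le D_0$. Let $N'\to N$.
\end{proof}

\begin{coro} \label{coro:Vol}
Every closed riemannian $n$-manifold has $\FillRad\le\sqrt{2n/(\pi e)}\,\Vol^{1/n}$. If it is essential, then $\Sys\le3\sqrt n\,\Vol^{1/n}$.
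\end{coro}

\begin{proof}
The kernel with a single possible observation is short for the metric $t^2g$, and it has $N=t^2\Vol(M,g)^{2/n}/(2\pi e)$. Apply Theorem~\ref{thm:Closed} and let $t\to0$. For essential manifolds, $\Sys\le6\FillRad$ by \cite[1.2.B]{Gromov:Filling}.
\end{proof}

\section{Universal Covers} \label{sec:Open}

A universal cover may be non-compact, so its states do not fit in a finite simplex. We first use a parameter manifold to detect the fundamental class on a compact set. We then apply the relative form of the Index Lemma.

\begin{thm} \label{thm:Main}
Let $(M,g)$ be a closed essential riemannian $n$-manifold, and let $K$ be a short kernel on its universal cover with $N=N(K)<1$. Then
\[
\Systor(M,g)^2\le\frac{16\,n\,N}{1-N}.
\]
In particular, if $\pi_1(M)$ is torsion-free, every short kernel has $N(K)\ge1$.
\end{thm}

The kernel need not be invariant under $\Gamma=\pi_1(M)$. Suppose that the inequality fails. Then we can choose $N'\in(N,1)$ and $\beta>0$ such that, in the notation \eqref{eqn:Constants},
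\begin{equation} \label{eqn:Assume}
\Systor(M,g)>2D_1,\qquad\text{where }D_1:=D_0+\beta .
\end{equation}
The rest of this section derives a contradiction.

\subsection{The Parameter Manifold} \label{ssec:Param}

Choose a subset of $\tM$ that is a finite union of $\Gamma$-orbits and comes within distance $\beta$ of every point. Let $\mathcal R$ be the simplicial complex whose simplices are its subsets of diameter at most $2D_1$. The action of $\Gamma$ on $\mathcal R$ is proper and cocompact. An element that fixes a point of $\mathcal R$ permutes the vertices of a simplex, so it has finite order and moves a point of $\tM$ by at most $2D_1$. By \eqref{eqn:Assume}, the action is free.

Let $\mu$ be a compactly supported probability measure with $D(\mu)<D_0$. Give each vertex $x$ the weight $\max\{D_1-d_\mu(x),0\}$. Some weight is positive, and any two vertices of positive weight are within distance $2D_1$. After normalization, the weights define a point $\Pi(\mu)\in\mathcal R$. It depends on $\mu$ equivariantly, and continuously on the function $d_\mu$.

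The compact polyhedron $\mathcal R/\Gamma$ is a retract of a closed oriented manifold $C$: embed it in a euclidean space and take the double of a smooth compact neighborhood that retracts onto it. Let $m=\dim C$, and let $\hat C\supset\mathcal R$ be the $\Gamma$-cover of $C$ induced by the retraction. The map $x\mapsto\Pi(\delta_x)$ descends to $f\colon M\to C$. Its composition with the classifying map of $\hat C$ classifies $\tM$. Since $M$ is essential,
\begin{equation} \label{eqn:Ess}
f_*[M]\ne0\quad\text{in }H_n(C).
\end{equation}

Consider the quotients by the diagonal actions,
\[
W=(\tM\times\hat C)/\Gamma,\qquad E=(\hat C\times\hat C)/\Gamma,
\]
and let $\Delta\cong C$ be the diagonal in $E$. The space $W$ is an $(n+m)$-manifold, and it fibers over $C$ with fibers $W_c$ isometric to $\tM$. A measure $\mu$ on $W_c$ with $D(\mu)<D_0$ determines a point
\[
\Pi_E(c,\mu)=[\Pi(\mu),\hat c\,]\in E,
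\]
where a lift $\hat c$ of $c$ is used to identify $W_c$ with $\tM$.

Let $W_1\subset W$ be the compact set of all $[x,\hat c\,]$ such that $x$ is a vertex of $\mathcal R$ and $\hat c$ lies in its closed star. Let $\ell\colon W\to[0,\infty]$ be the distance to $W_1$ measured within the fibers. Its finite sublevel sets are compact. By the definition of $\Pi$,
\begin{equation} \label{eqn:Near}
\Pi_E(c,\mu)\in\Delta\quad\Longrightarrow\quad\int\ell\,d\mu\le D_1 .
\end{equation}

\begin{lem} \label{lem:Thom}
Let $W_0\subset W$ be a compact submanifold of codimension zero whose interior contains $\{\ell\le D_1\}$. Define $F\colon W\to E$ by $F(w)=\Pi_E(c,\delta_w)$ for $w\in W_c$. Then $F_*[W_0,\partial W_0]\neq0$ in $H_{n+m}(E,E\smallsetminus\Delta)$.
\end{lem}

\begin{proof}
The first projection $E\to C$ is a bundle with oriented fiber $\hat C$ and section $\Delta$. Let $\tau\in H^m(E,E\smallsetminus\Delta)$ be the Thom class of this section. The map $F$ identifies the bundle $W\to M$ with the pull-back of $E$ by $f$. So $F^*\tau$ is the Thom class of a section of $W\to M$, which lies in the interior of $W_0$ by \eqref{eqn:Near}. Hence $F^*\tau\cap[W_0,\partial W_0]$ projects to $\pm[M]$. It follows that $\tau\cap F_*[W_0,\partial W_0]$ projects to $\pm f_*[M]$, which is non-zero by \eqref{eqn:Ess}.
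\end{proof}

\subsection{A Family of States} \label{ssec:Family}

We make the following choices, in this order.

\subsubsection*{The scale and the cut-off}
Choose $s<1$ as in Lemma~\ref{lem:Gauss} for $X=\tM$, with $4\sqrt n\,s<D_0$. Each $w\in W_c$ then has its state $\nu_w$ on $W_c$. Choose $A>0$ and $R>2D_1$ with
\[
\tfrac n2\log(2\pi es^2)+A>T,\qquad AD_1/R<\eta .
\]
Let $\chi\colon W\to[0,A]$ be continuous, equal to $0$ on $\{\ell\le R\}$, and equal to $A$ outside a compact set. Take $W_0$ as in Lemma~\ref{lem:Thom}, so large that $\chi=A$ on the support of $\nu_w$ for every $w\in\partial W_0$. In particular, $\ell>R$ on $\partial W_0$.

\subsubsection*{The charts}
Let $\{\rho_i\}$ be a finite partition of unity on $C$ such that $\hat C$ has a section near the support of each $\rho_i$. The sections give isometries $\phi_{i,c}\colon W_c\to\tM$. The transition maps are locally constant in $c$ with values in $\Gamma$, and only finitely many occur on the supports. Choose a compact set $X_0\subset\tM$ that contains $\phi_{i,c}(W_0\cap W_c)$ for all $i$ and all $c\in\operatorname{supp}\rho_i$. Let $X_1$ be the closed $1$-neighborhood of the union of its images under the transition maps.

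\subsubsection*{The kernels}
Apply Lemma~\ref{lem:Finite} to $K$ and $X_1$, with $B=\sup_x\|\nu_x\|_\infty$ and error $\eta/2$, to get $K'$. We observe a point $w\in W_c$ as follows. Choose $i$ with probability $\rho_i(c)$, and report $i$ together with a $K'$-observation of $\phi_{i,c}(w)$. Then, with a small fixed probability, replace the report by a uniformly random one.

This defines a positive finite kernel on each fiber, depending continuously on $c$. It is short, by convexity of the norm and concavity of the variance. Before the last step, its mutual information is $\sum_i\rho_i(c)I_{K'}((\phi_{i,c})_*\mu)$. So if the last probability is small enough, then
\begin{equation} \label{eqn:Hbound}
H(\mu)\le T-4\eta
\end{equation}
for every state $\mu\le B$ on $W_c$ that is supported in $X_1$ in each chart with $\rho_i(c)>0$.

\subsubsection*{The states}
Take a fine finite net $\{x_l\}$ in $X_0$. Let $P$ be a product of copies of the open simplex on this net, one for each $i$. For $(c,p)\in C\times P$, put
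\[
\mu_{c,p}=\sum_{i,l}\rho_i(c)\,p_{il}\,(\phi_{i,c}^{-1})_*\nu_{x_l}.
\]
These states satisfy \eqref{eqn:Hbound}. As in \S\ref{sec:Closed}, choose a continuous map $\pi$ from $X_0$ to the open simplex such that $\sum_l\pi_l(x)\nu_{x_l}$ is close to $\nu_x$. For $w\in W_0$ lying over $c\in\operatorname{supp}\rho_i$, set $p_i(w)=\pi(\phi_{i,c}(w))$. Extend $p_i$ to a continuous map from $W_0$ to the open simplex by Tietze's theorem. We obtain a map
\[
\iota\colon W_0\to C\times P,\qquad\iota(w)=(c,p(w)),
\]
with $\mu_{\iota(w)}$ as close to $\nu_w$ in $L^1$ as we wish. We require in particular that $d_{\mu_{\iota(w)}}(w)\le2\sqrt n\,s$.

\subsection{Conclusion of the Argument}

\begin{proof}[Proof of Theorem~\ref{thm:Main}]
On $C\times P$, define
\[
H^+(c,p)=H(\mu_{c,p})+\int\chi\,d\mu_{c,p}+2\eta+\varepsilon\sum_{i,l}\log p_{il}.
\]
To index the Lipschitz functions in \eqref{eqn:Size} independently of $c$, we use the functions $\sum_i\rho_i(c)\,f_i\circ\phi_{i,c}$, where each $f_i$ is $1$-Lipschitz on $\tM$ and vanishes at a base point. Up to constants, these are exactly the $1$-Lipschitz functions on $W_c$.

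The functions $S_j$ and $H^+$, and their first two derivatives in $p$, are jointly continuous. For the term $h(\mu_{c,p})$ this follows from dominated convergence, even where some $\rho_i$ vanishes, because $|\partial\mu/\partial p_{il}|\le\mu/p_{il}$. As before, $S$ has a positive lower bound. So Lemmas~\ref{lem:Convex} and~\ref{lem:Index} apply, and
\begin{equation} \label{eqn:Vanish}
H_{n+m}(\Omega,\Omega_T)=0.
\end{equation}
If the approximation is close and $\varepsilon$ is then chosen small, Lemma~\ref{lem:Gauss} and the choice of $A$ show that $\iota$ maps $(W_0,\partial W_0)$ into $(\Omega,\Omega_T)$.

Let $U\subset\Omega$ be the open set where $D(\mu_{c,p})<D_0$. It contains $\iota(W_0)$. It also contains the relatively closed set $\Omega\smallsetminus\Omega_T$, on which $\psi(S)<T$. The map $\Pi_E$ is defined on $U$. Let $\Sigma\subset U$ be the preimage of $\Delta$. On $\Sigma$, Markov's inequality and \eqref{eqn:Near} give $\int\chi\,d\mu\le AD_1/R<\eta$, and so $H^+<T$ by \eqref{eqn:Hbound}. Thus $\Sigma\subset\Omega\smallsetminus\Omega_T$, and $\Sigma$ is closed in $\Omega$. By \eqref{eqn:Vanish} and excision, the class $\iota_*[W_0,\partial W_0]$ vanishes in
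\[
H_{n+m}(\Omega,\Omega\smallsetminus\Sigma)\cong H_{n+m}(U,U\smallsetminus\Sigma).
\]
Therefore $(\Pi_E\circ\iota)_*[W_0,\partial W_0]=0$ in $H_{n+m}(E,E\smallsetminus\Delta)$.

On the other hand, each measure $\mu=(1-t)\mu_{\iota(w)}+t\delta_w$ with $0\le t\le1$ has $d_\mu(w)\le2\sqrt n\,s$, and hence $D(\mu)<D_0$. Applying $\Pi_E$ to these measures gives a homotopy from $\Pi_E\circ\iota$ to $F$. If it meets $\Delta$ at $w$, then \eqref{eqn:Near} gives $\ell(w)\le D_1+2\sqrt n\,s<R$, so $w\notin\partial W_0$. It is therefore a homotopy of pairs, and $F_*[W_0,\partial W_0]=0$. This contradicts Lemma~\ref{lem:Thom}.
\end{proof}

\section{Aspherical Manifolds} \label{sec:Asph}

A natural kernel need not be short for the given metric. However, Theorem~\ref{thm:Main} holds for every metric, so we may apply it to a slight enlargement of the Fisher metric of the kernel.

\subsection{Entropy and the Fisher Metric}

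Let $k$ be a positive continuous $\Gamma$-invariant function on $\tM\times\tM$ with $\int k(x,z)\,d\Vol(z)=1$ for all $x$. We call $k$ \emph{regular} if $x\mapsto\sqrt{k(x,\cdot)}$ is a $C^1$ map into $L^2(\tM)$, and the integral
\[
\mathcal E(x):=-\int k(x,z)\log k(z,x)\,d\Vol(z)
\]
converges absolutely and locally uniformly. The \emph{Fisher metric} is the continuous invariant tensor $\mathcal F_x(v,v)=4\|\partial_v\sqrt{k(x,\cdot)}\|_{L^2}^2$.

\begin{lem} \label{lem:Fisher}
Let $k$ be regular, and let $\lambda\in\R$ satisfy $\mathcal E+\frac12\log\det_g\mathcal F<\lambda$ everywhere. Then there is a smooth metric $G\ge\mathcal F$ on $M$ for which the kernel $K_x=k(x,\cdot)\,d\Vol_g$ is short and has $2\pi e\,N(K)\le e^{2\lambda/n}$.
\end{lem}

\begin{proof}
Let $G$ be a smooth approximation of $\mathcal F+\varepsilon g$. For small $\varepsilon$, compactness lets us arrange that $G\ge\mathcal F$ and $\mathcal E+\frac12\log\det_gG<\lambda$. The derivative of $K\varphi$ along $v$ is
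\[
2\int\big(\varphi-K\varphi(x)\big)\sqrt k\;\partial_v\sqrt k\;d\Vol,
\]
so the Cauchy--Schwarz inequality gives \eqref{eqn:Short} for $G$.

Let $Y$ have density $\mu$ with respect to $\Vol_g$, and let $\zeta$ be its observation. The function $k(z,y)/\mu(y)$ has integral at most $1$ against the product of the laws of $Y$ and $\zeta$. By Jensen's inequality,
\[
I_K(\mu)\ge\E\log\frac{k(\zeta,Y)}{\mu(Y)}=h(\mu)-\int\mathcal E\,d\mu .
\]
Computing the entropy with respect to $G$ instead of $g$ adds $\frac12\int\log\det_gG\,d\mu$. So, for the metric $G$, we have $h-I_K\le\lambda$ on all states.
\end{proof}

\begin{thm} \label{thm:Stam}
Let $(M,g)$ be a closed essential riemannian $n$-manifold with torsion-free fundamental group. For every regular $k$, there is a point $x\in\tM$ with
\[
\mathcal E(x)+\tfrac12\log{\det}_g\mathcal F_x\ge\tfrac n2\log(2\pi e).
\]
\end{thm}

\begin{proof}
Otherwise, by compactness, Lemma~\ref{lem:Fisher} applies with some $\lambda<\frac n2\log(2\pi e)$. This contradicts Theorem~\ref{thm:Main} for $(M,G)$.
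\end{proof}

\subsection{Gaussian Volumes}

Let $k(x,\cdot)$ be the density of $\gamma_{x,\sigma}$. The function $d^2$ is smooth near $(x,z)$ unless $z$ lies in the cut locus of $x$, which has measure zero. Its gradient in $x$ has norm $2d$, and the volume of balls in $\tM$ grows at most exponentially. So $k$ is regular, by dominated convergence. Put
\[
q(x):=\frac1{n\sigma^2}\int d(x,z)^2\,d\gamma_{x,\sigma}(z)=1+\frac\sigma n\,\frac\partial{\partial\sigma}\log V(x,\sigma).
\]
The tensor $\mathcal F_x$ is the covariance of the differential of $d(\cdot,z)^2/2\sigma^2$ at $x$. Its trace is therefore at most $nq/\sigma^2$, and
\[
\tfrac12\log{\det}_g\mathcal F_x\le\tfrac n2\log(q/\sigma^2)\le\tfrac n2(q-1)-\tfrac n2\log\sigma^2 .
\]
Directly from the definition,
\[
\mathcal E(x)=\tfrac n2\,q+\tfrac n2\log(2\pi\sigma^2)+\int\log V(z,\sigma)\,d\gamma_{x,\sigma}(z).
\]
Adding these, we obtain, on the universal cover of any closed manifold,
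\begin{equation} \label{eqn:W}
\mathcal E(x)+\tfrac12\log{\det}_g\mathcal F_x-\tfrac n2\log(2\pi e)\le\int\log V\,d\gamma_{x,\sigma}+\sigma\frac\partial{\partial\sigma}\log V(x,\sigma).
\end{equation}

\begin{thm} \label{thm:Gauss}
Let $M$ be a closed aspherical manifold, or any closed essential manifold with torsion-free fundamental group. For every metric on $M$ and every $\sigma>0$, there is a point $x\in\tM$ with
\[
\int\log V(z,\sigma)\,d\gamma_{x,\sigma}(z)+\sigma\,\frac{\partial}{\partial\sigma}\log V(x,\sigma)\ge0.
\]
In particular, at no scale can $V<1$ and $\partial V/\partial\sigma\le0$ both hold on all of $\tM$.
\end{thm}

\begin{proof}
A closed aspherical manifold is essential and has torsion-free fundamental group. Combine Theorem~\ref{thm:Stam} with \eqref{eqn:W}.
\end{proof}

\begin{rem}
Finite covers of rationally essential manifolds are essential. So Theorems~\ref{thm:Stam} and~\ref{thm:Gauss} also hold for rationally essential manifolds with virtually torsion-free fundamental group.
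\end{rem}

\subsection{The Infinitesimal Limit} \label{ssec:Scal}

\begin{coro} \label{coro:Scal}
If a closed essential riemannian $n$-manifold has $\Scal\ge\kappa>0$, then $\Systor(M,g)\le4n/\sqrt\kappa$. In particular, $\pi_1(M)$ has torsion and $M$ is not aspherical.
\end{coro}

\begin{proof}
In normal coordinates the volume density is $1-\frac16\mathrm{Ric}(\xi,\xi)+O(|\xi|^3)$. Hence, uniformly as $\sigma\to0$,
\[
V=1-\tfrac16\sigma^2\Scal+o(\sigma^2),\qquad\sigma\,\partial_\sigma V=-\tfrac13\sigma^2\Scal+o(\sigma^2),\qquad\sigma^2\mathcal F\to g.
\]
The right side of \eqref{eqn:W} is thus at most $-\frac12\kappa\sigma^2+o(\sigma^2)$. Lemma~\ref{lem:Fisher} gives a metric $G\ge(1-o(1))g/\sigma^2$ and a short kernel with $N\le1-\kappa\sigma^2/n+o(\sigma^2)$. Apply Theorem~\ref{thm:Main} to $(M,G)$ and let $\sigma\to0$.
\end{proof}

The round $\RP^n$ has systole $\pi$ and scalar curvature $n(n-1)$. By the proof just given, the best constant in place of $16$ in Theorem~\ref{thm:Main} is at least $\pi^2(n-1)/n$. We have not determined it.

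\subsection{Comparison with Gromov's Conjecture}

If $V(x,\sigma)$ does not depend on $x$, Theorem~\ref{thm:Gauss} says that $\sigma\log V$ is non-decreasing, and so $V\ge1$ at every scale. In general, the point provided by the theorem depends on $\sigma$, and we cannot integrate the inequality. Our argument treats one kernel at a time, each in its own Fisher metric. To remove the derivative term along these lines, one would need a version of Lemma~\ref{lem:Convex} for kernels at several scales at once.

\begin{thebibliography}{99}

\bibitem{BCG} G.~Besson, G.~Courtois, and S.~Gallot, \emph{Entropies et rigidit\'es des espaces localement sym\'etriques de courbure strictement n\'egative}, Geom. Funct. Anal. \textbf{5} (1995), 731--799.

\bibitem{Braess} D.~Braess, \emph{Morse-Theorie f\"ur berandete Mannigfaltigkeiten}, Math. Ann. \textbf{208} (1974), 133--148.

\bibitem{Caffarelli} L.~Caffarelli, \emph{Monotonicity properties of optimal transportation and the FKG and related inequalities}, Comm. Math. Phys. \textbf{214} (2000), 547--563.

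\bibitem{CV} O.~Chodosh and N.~Vikman, \emph{Macroscopic scalar curvature bounds on surfaces}, arXiv:2609.00186.

\bibitem{Efr} S.~Yu. Efroimovich, \emph{Information contained in a sequence of observations}, Problems Inform. Transmission \textbf{15} (1979), 178--189.

\bibitem{Eldan} R.~Eldan, \emph{Thin shell implies spectral gap up to polylog via a stochastic localization scheme}, Geom. Funct. Anal. \textbf{23} (2013), 532--569.

\bibitem{Gray} R.~M. Gray, \emph{Entropy and Information Theory}, 2nd ed., Springer, 2011.

\bibitem{Gromov:Filling} M.~Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. \textbf{18} (1983), 1--147.

\bibitem{Gromov:Large} M.~Gromov, \emph{Large Riemannian manifolds}, Lecture Notes in Math. \textbf{1201}, Springer, 1986, 108--121.

\bibitem{GL} M.~Gromov and H.~B. Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group. I}, Ann. of Math. \textbf{111} (1980), 209--230.

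\bibitem{Guth:Hyp} L.~Guth, \emph{Systolic inequalities and minimal hypersurfaces}, Geom. Funct. Anal. \textbf{19} (2010), 1688--1692.

\bibitem{Guth:Metaphors} L.~Guth, \emph{Metaphors in systolic geometry}, Proceedings of the ICM 2010, vol.~II, 745--768.

\bibitem{Guth:Balls} L.~Guth, \emph{Volumes of balls in large Riemannian manifolds}, Ann. of Math. \textbf{173} (2011), 51--76.

\bibitem{KZ} B.~Kong and X.~Zhu, \emph{Positive scalar curvature and volume growth}, arXiv:2608.14438.

\bibitem{Nabutovsky} A.~Nabutovsky, \emph{Linear bounds for constants in Gromov's systolic inequality and related results}, Geom. Topol. \textbf{26} (2022), 3123--3142.

\bibitem{Nakamura} K.~Nakamura, \emph{On isosystolic inequalities for $T^n$, $\RP^n$, and $M^3$}, arXiv:1306.1617.

\bibitem{OpenAI} OpenAI, \emph{Positive scalar curvature forces rational inessentiality}, preprint, September 2026, \texttt{github.com/openai/math}.

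\bibitem{Perelman} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.

\bibitem{SY} R.~Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. \textbf{28} (1979), 159--183.

\bibitem{Sha} J.-P. Sha, \emph{$p$-convex Riemannian manifolds}, Invent. Math. \textbf{83} (1986), 437--447.

\bibitem{Stam} A.~J. Stam, \emph{Some inequalities satisfied by the quantities of information of Fisher and Shannon}, Information and Control \textbf{2} (1959), 101--112.

\bibitem{Wu} H.~Wu, \emph{Manifolds of partially positive curvature}, Indiana Univ. Math. J. \textbf{36} (1987), 525--548.

\end{thebibliography}

\end{document}
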